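# Product rigidity and primeness for von Neumann algebras of acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_1,\dots,G_n$ be icc acylindrically hyperbolic groups. We prove that every group $H$ with $L(H)\cong L(G_1\times\dots\times G_n)^t$ splits as $H_1\times\dots\times H_n$, with $L(H_i)$ stably isomorphic to $L(G_i)$. The product may also contain relatively solid groups and the amalgams studied by Curda and Drimbe. Consequently, W\*-superrigidity is closed under finite products of all these groups. We also prove that the factor of every icc acylindrically hyperbolic group is prime, as conjectured by Chifan, Kida and Pant. No exactness or other approximation property is assumed.

## 1. Introduction

### Previous results

A class of groups satisfies *product rigidity* if, for $G_i$ in the class, every group $H$ with $L(H)\cong L(G_1\times\dots\times G_n)^t$ splits as a corresponding direct product. Chifan, de Santiago and Sinclair discovered this for icc hyperbolic groups [CSS], and it was extended to biexact groups in [CDD]. Drimbe [Dr] proved it for a class of groups with s-malleable deformations. He also pointed out that closure of W\*-superrigidity under direct products is open.

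Two recent papers treat special amalgamated free products.

* Curda and Drimbe [CD, Theorem C] proved product rigidity for the class $\mathcal C_{AFP}$. It consists of the groups $K_1*_\Sigma K_2$ with $\Sigma$ icc amenable and each $K_l$ a product of two icc, non-amenable, relatively solid groups. They deduced that products of groups from a subclass $\mathcal C^0_{AFP}$ are W\*- and C\*-superrigid [CD, Theorem A and Corollary B].
* Ariza Mejía, Chifan and Fernández Quero [ACF] obtained analogous results, with superrigidity for $t\le1$, for a class $\mathcal{AT}$. It consists of amalgams of property (T) wreath-like products over almost malnormal subgroups.

Here $G$ is *relatively solid* if, for every trace-preserving action $G\curvearrowright N$ and all commuting subalgebras $P,Q$ of a corner of $N\rtimes G$, either $P\prec N$ or $Q$ is amenable relative to $N$.

For general acylindrically hyperbolic groups, even primeness of $L(G)$ was a conjecture [CKP, Conjecture 8.2]. The most recent progress I know of is due to Chifan, Toyosawa and Yang [CTY]. They prove primeness for finitely generated non-elementary groups that are hyperbolic relative to finitely many exact proper subgroups, and they record the general conjecture as open.

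### New results

Let $\mathscr G$ be the class of countable non-amenable icc groups that are

* **(a)** acylindrically hyperbolic, or
* **(b)** in $\mathcal C_{AFP}$, or
* **(c)** relatively solid.

**Theorem A.** *Let $G_1,\dots,G_n\in\mathscr G$ and $t>0$. Let $H$ be any group with $L(H)=L(G_1\times\dots\times G_n)^t$. Then there are a decomposition $H=H_1\times\dots\times H_n$, numbers $t_i>0$ with $t_1\cdots t_n=t$, and a unitary $u$ such that $uL(H_i)u^*=L(G_i)^{t_i}$ for all $i$.*

The product rigidity theorem of [CD] is the case in which every $G_i$ has type (b). Type (a) includes the following groups; see [DGO, Os, MO].

* Mapping class groups of closed orientable surfaces of genus at least $3$, and $\mathrm{Out}(F_m)$ for $m\ge3$.
* All icc groups that are hyperbolic relative to proper subgroups.
* All icc amalgams $K_1*_CK_2$ with $C\ne K_1,K_2$ and $C\cap gCg^{-1}$ finite for some $g$. Nothing else is assumed about $K_1$, $K_2$ or $C$. In particular, this covers $\mathcal{AT}$.

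Call $G$ *W\*-superrigid* if every isomorphism $\varphi:L(G)^t\to L(H)$ forces $t=1$ and has the form
$$\varphi(u_g)=\chi(g)\,wv_{\delta(g)}w^*,\tag{1.1}$$
where $\delta:G\to H$ is a group isomorphism, $\chi$ is a character and $w\in L(H)$ is a unitary. Call $G$ *W\*-superrigid for $t\le1$* if this holds whenever $0<t\le1$.

**Corollary B.** *Let $G_1,\dots,G_n\in\mathscr G$ and $G=G_1\times\dots\times G_n$.*

1. *If every $G_i$ is W\*-superrigid, then so is $G$. The same holds for W\*-superrigidity for $t\le1$.*
2. *Suppose that every $G_i$ is W\*-superrigid for $t\le1$ and has trivial amenable radical. (The latter is automatic in type (a).) Then every isomorphism $C_r^*(G)\to C_r^*(H)$ has the form (1.1).*

This contains the superrigidity theorems for finite products in both [CD] and [ACF]. It also applies to products that mix $\mathcal C^0_{AFP}$ and $\mathcal{AT}$.

**Theorem C.** *If $G$ is a countable icc acylindrically hyperbolic group, then $L(G)$ is prime.*

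*More generally, let $G_1,\dots,G_n$ be such groups, and suppose that $L(G_1\times\dots\times G_n)^t=P\bar\otimes Q$ with $P,Q$ II$_1$ factors. Then, up to unitary conjugacy and amplifications, $P=L(\prod_{i\in I}G_i)$ and $Q=L(\prod_{i\notin I}G_i)$ for some $I\subset\{1,\dots,n\}$.*

### Method

The strong projection axioms of [BBFS] give pairs of "half-spaces" in $G$ whose translates are exactly nested (Section 3). Nesting yields a bilinear estimate, inspired by the Cotlar identities of [MR, GPX]. Related $L^p$ estimates for free products were applied to ultrapowers in [HI].

We use this estimate to define *quiet* subalgebras, an analogue of elliptic subgroups (Section 4). Quietness is a linear condition. This allows it to pass from a group of unitaries to the algebra that the group generates.

Boundary amenability then produces quiet subalgebras. That step follows ideas of [Oz, BC, BIP]; compare also [Oy]. Finally, we split $H$ by combining the partial flips of [IM] with the height theorem of [IPV] (Section 5).

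## 2. Standard facts

From now on, $\otimes$ denotes the von Neumann tensor product and $\odot$ the algebraic one. We write $\mathbb E_Q$ for the trace-preserving conditional expectation and $\mathcal N(Q)$ for the unitary normalizer.

The notation $P\prec Q$ refers to Popa's intertwining. We write $P\prec^sQ$ if $Pp\prec Q$ for every nonzero projection $p$ in the relative commutant of $P$. We write $P\lessdot Q$ if $P$ is amenable relative to $Q$. Equivalently, ${}_ML^2(M)_P$ is weakly contained in ${}_M(L^2(M)\otimes_QL^2(M))_P$ [OP2, PV].

**(F1)** [Po; Va, Remark 3.3]. Let $\mathcal G$ be a group of unitaries generating $P\subset M$. Then $P\not\prec Q$ if and only if some sequence $x_m\in\mathcal G$ satisfies $\|\mathbb E_Q(ax_mb)\|_2\to0$ for all $a,b\in M$. One sequence can be chosen for finitely many algebras $Q$ at once. In particular, $P\prec_{M\otimes R}Q\otimes R$ implies $P\prec_MQ$ for every tracial $R$.

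**(F2)** [DHI, Lemmas 2.4 and 2.6; OP2, Proposition 2.4]. If $P\prec Q\prec^sR$, then $P\prec R$. If $P\prec^sQ$, then $P\lessdot Q$. The relation $\lessdot$ is transitive. If $\mathcal N(P)'\cap M=\mathbb C$ and $P\prec Q$, then $P\prec^sQ$.

**(F3)** [DHI, Lemma 2.8; PV, Proposition 2.7]. Let $Q_1,Q_2$ be subproducts of a fixed finite tensor product decomposition of $M$, and let $P\subset pMp$. If $P\prec^sQ_1$ and $P\prec^sQ_2$, then $P\prec^sQ_1\cap Q_2$. The same holds for $\lessdot$.

**(F4)** If $P\prec_MQ$, then $Q'\cap M\prec_MP'\cap M$ [Va, Lemma 3.5].

Suppose that $M=A\otimes B$ with $A,B$ II$_1$ factors, and that $P\prec A$ is a II$_1$ subfactor with $P'\cap M$ a factor. Then $uPu^*\subset A^s$ for a unitary $u$ and a *re-amplification* $M=A^s\otimes B^{1/s}$ [OP1, Proposition 12]. Since $A\prec^sA^s\prec^sA$, re-amplification does not affect intertwining into $A$ or into $B$.

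For an icc group $H$ and $M=L(H)$, let $\Delta:M\to M\otimes M$ be the comultiplication, $\Delta(v_h)=v_h\otimes v_h$. Then $\Delta(M)'\cap(M\otimes M)=\mathbb C$, and the flip of $M\otimes M$ fixes $\Delta(M)$ pointwise.

**(F5)** [IPV, Proposition 7.2]. If $\Delta(M)\prec M\otimes Q$, then $M\prec Q$. If $P\subset M$ is a non-amenable subfactor, then $\Delta(P)p\not\lessdot M\otimes1$ for every nonzero projection $p\in\Delta(P)'\cap(M\otimes M)$.

**(F6)** [IPV, Theorem 3.1]. Let $\Lambda$ be icc and $\sigma\in\mathrm{Aut}(L(\Lambda))$. Put $\mathrm{ht}(x)=\max_s|\tau(xv_s^*)|$. If $\inf_s\mathrm{ht}(\sigma(v_s))>0$, then there are a unitary $w$ and $\delta\in\mathrm{Aut}(\Lambda)$ with $w\sigma(v_s)w^*\in\mathbb Tv_{\delta(s)}$ for all $s$.

The last fact is needed only for groups of type (b).

**(F7)** [CD, Theorem 2.10 and Lemma 3.3]. Let $G=K_1*_\Sigma K_2\in\mathcal C_{AFP}$, and let $N\otimes L(G)$ be a group factor.

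1. Let $P,Q$ be commuting subalgebras. Then one of the following holds: $P$ or $Q$ intertwines into $N\otimes L(\Sigma)$; $P\vee Q\prec N\otimes L(K_l)$ for some $l$; or $P\vee Q\lessdot N\otimes L(\Sigma)$.
2. Let $P_0,P_1,P_2$ be commuting subalgebras. Suppose that, for $l=1,2$, the algebra $P_l$ is a factor and $P_lp\not\lessdot N$ for all nonzero projections $p$ in its relative commutant. Then $P_0\prec N$.

## 3. Half-spaces in an acylindrically hyperbolic group

Let $G$ be a countable acylindrically hyperbolic group. Choose a loxodromic element for a non-elementary acylindrical action, and let $E$ be the maximal virtually cyclic subgroup containing it. Put $\mathbf Y=G/E$ and $Y_0=E\in\mathbf Y$.

Nearest-point projections between the translates of an $E$-orbit satisfy the projection axioms of [BBF]; see [DGO, §§4.5 and 6.1]. By [BBFS, Theorem 4.1], they can be changed equivariantly, by a bounded amount, so as to satisfy the strong axioms.

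We thus obtain $\theta>0$ and $G$-equivariant symmetric functions $d_Y:(\mathbf Y\setminus\{Y\})^2\to[0,\infty)$. They satisfy the triangle inequality and the following conditions.

* **(S1)** $d_Y(X,X)\le\theta$.
* **(S2)** If $d_Y(X,Z)>\theta$, then $d_Z(X,\cdot)=d_Z(Y,\cdot)$.
* **(S3)** For all $X,Z$, the set $\{Y:d_Y(X,Z)>\theta\}$ is finite.
* **(S4)** For $X\ne Y$, we have $d_Y(X,gX)\to\infty$ as $g\to\infty$ in the stabilizer of $Y$.

Condition (S4) holds because $E$ acts properly on its orbit.

Fix $Y_1\ne Y_0$. We allow group elements as arguments of $d_Y$ by the following convention: $h\in G$ stands for $hY_0$ if $hY_0\ne Y$, and for $hY_1$ otherwise. Equivariance, the triangle inequality, (S1) and (S3) persist. So does (S2), with $h$ in place of $X$. Indeed, its conclusion is trivial if $hY_0=Y$, and its hypothesis fails if $hY_0=Z$.

For $r\ge0$, put
$$c=3\theta,\qquad D(h)=d_{Y_0}(Y_1,h),\qquad A_r=\{h:D(h)\le r\},\qquad B_r=G\setminus A_r .$$
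A *separated pair* is a pair $(A_r,B_s)$ or $(B_s,A_r)$ with $s\ge r+c$.

For an ultrafilter $\alpha\in\beta G$ and $g\in G$, put
$$W_K(g,\alpha)=\{Y\in\mathbf Y: d_Y(g,h)>K\text{ for $\alpha$-almost every }h\}.$$

**Lemma 3.1.**

1. *The set $A_\theta$ and all the sets $B_s$ are infinite.*
2. *The set $E(r)=\{g\in E:gA_r\cap A_r\ne\emptyset\}$ is finite.*
3. *Let $A=A_r$ and $B=B_s$ with $s\ge r+c$. Suppose that $g\notin E$, $A\cap gA\ne\emptyset$ and $B\cap gB\ne\emptyset$. Then either $A\subset gA$ and $gB\subset B$, or $gA\subset A$ and $B\subset gB$.*
4. *If $(X,X')$ is separated and $W_{3\theta}(1,\alpha)$ is finite, then $\{g\in X:g^{-1}X'\in\alpha\}$ is finite. In particular, $\{g\in X:gk\in X'\}$ is finite for every $k\in G$.*

*Proof.* (1) For $g\in E$ we have $D(g)=d_{Y_0}(Y_1,gY_1)$, so $B_s$ is infinite by (S4). All but finitely many $g$ in the stabilizer of $Y_1$ satisfy $d_{Y_1}(g,Y_0)>\theta$. For these, (S2) gives $D(g)=d_{Y_0}(Y_1,Y_1)\le\theta$.

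(2) If $g\in E(r)$, then $d_{Y_0}(Y_1,gY_1)\le2r$. Now apply (S4).

(3) Put $Z=gY_0$ and $D'(h)=D(g^{-1}h)=d_Z(gY_1,h)$. Put also $a=d_{Y_0}(Y_1,Z)$ and $b=d_Z(gY_1,Y_0)$. The triangle inequality and (S2) give
$$|D(h)-a|>\theta\ \Rightarrow\ D'(h)=b,\qquad |D'(h)-b|>\theta\ \Rightarrow\ D(h)=a.$$

Suppose that $a>r+\theta$. Then $D'=b$ on $A$. Since $A$ meets $gA$, we get $b\le r$ and $A\subset gA$. The second implication now gives $D=a$ on $gB$. Since $gB$ meets $B$, we get $gB\subset B$.

Suppose that $a\le r+\theta$. Then $D'=b$ on $B$, so $b>s$ and $B\subset gB$. Hence $D=a$ on $gA$, and so $gA\subset A$.

(4) If $g\in X$ and $gh\in X'$, then
$$d_{g^{-1}Y_0}(1,h)=d_{Y_0}(g,gh)\ge|D(g)-D(gh)|>3\theta.$$
So every $g$ in the set under consideration satisfies $g^{-1}Y_0\in W_{3\theta}(1,\alpha)$. The set therefore meets only finitely many cosets $Eg$.

Let $g,g'$ be two of its elements in the same coset. If $X=A_r$, then $g,g'\in A_r$. If $X'=A_r$, then $gh,g'h\in A_r$ for some $h$. In both cases $g'g^{-1}\in E(r)$, so the set is finite.

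For the last assertion, take $\alpha$ principal and use (S3). ∎

Define the Borel set
$$\Omega=\{\alpha\in\beta G: W_{3\theta}(g,\alpha)\text{ is infinite for some }g\in G\}.$$

**Lemma 3.2.** *The set $\Omega$ is invariant under left and right translations. There are Borel maps $\mu_n:\Omega\to\mathrm{Prob}(\mathbf Y)$ such that, for all $\alpha\in\Omega$ and $g\in G$,*
$$\mu_n(\alpha g)=\mu_n(\alpha),\qquad\|\mu_n(g\alpha)-g\mu_n(\alpha)\|_1\to0 .$$

*Proof.* Left invariance follows from equivariance. Fix $\alpha$ and $g_0$ with $W_{3\theta}(g_0,\alpha)$ infinite. Statements about $h$ below are meant for $\alpha$-almost every $h$.

*Right invariance.* Fix $k\in G$ and $Y\in\mathbf Y$. The number of $Z$ with $d_Z(h,hk)>\theta$ is finite and independent of $h$. Hence only finitely many $Z$ satisfy this inequality almost everywhere. We can therefore choose $Z\in W_{3\theta}(g_0,\alpha)\setminus\{Y\}$ with $d_Z(g_0,Y)\le\theta$ and $d_Z(h,hk)\le\theta$.

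Both $d_Z(h,Y)$ and $d_Z(hk,Y)$ then exceed $\theta$. By (S2), $d_Y(h,\cdot)=d_Y(Z,\cdot)=d_Y(hk,\cdot)$. Thus $W_K(g,\alpha k)=W_K(g,\alpha)$ for all $K$ and $g$.

*An order.* Write $W(g)=W_{2\theta}(g,\alpha)$. By (S3), this set contains all but finitely many elements of $W_{3\theta}(g_0,\alpha)$. As in [BBFS, §2], for distinct $Y,Z\in W(g)$ write $Y<Z$ if $d_Y(g,Z)>\theta$. In that case, two applications of (S2) give
$$d_Z(g,\cdot)=d_Z(Y,\cdot),\qquad d_Y(h,\cdot)=d_Y(Z,\cdot).\tag{3.1}$$
In particular, $Z<Y$ fails.

If $Y<Z$ fails, then $d_Y(h,Z)>\theta$. Hence $d_Z(g,Y)=d_Z(g,h)>\theta$, that is, $Z<Y$.

If $X<Y<Z$, then (3.1) gives $d_Y(X,Z)=d_Y(g,h)>\theta$. Hence $d_X(g,Z)=d_X(g,Y)>\theta$, that is, $X<Z$.

So $<$ is a total order. By (S3) every element has finitely many predecessors, so the order type is $\mathbb N$.

*Common tails.* Given $g$ and $g'$, choose $Y\in W(g)\cap W(g')$. If $Y<Z$ in $W(g)$, then (3.1) gives $d_Y(g',Z)=d_Y(g',h)>\theta$. Hence $d_Z(g',\cdot)=d_Z(Y,\cdot)=d_Z(g,\cdot)$. By symmetry, the ordered sets $W(g)$ and $W(g')$ coincide after $Y$.

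Let $\mu_n(\alpha)$ be the uniform measure on the first $n$ elements of $W(1)$. This is a right invariant Borel map. The measure $g^{-1}\mu_n(g\alpha)$ is uniform on the first $n$ elements of $W(g^{-1})$. The common tail gives the required convergence. ∎

## 4. Quiet subalgebras

Keep $G$ as in Section 3. Let $N$ be any tracial von Neumann algebra, and put $M=N\otimes L(G)$ and $M_{\rm alg}=N\odot\mathbb CG$. Write $x=\sum_gx_gu_g$ with coefficients in $N$. For $X\subset G$, let $e_X$ be the projection on $L^2(M)$ given by $e_Xx=\sum_{g\in X}x_gu_g$.

### A bilinear estimate

**Lemma 4.1.** *For every separated pair $(X,X')$ there is a constant $C$ such that*
$$\|(e_Xx)^*(e_{X'}w)\|_2\le C\|x\|\|w\|\qquad(x,w\in M).$$

*Proof.* By taking adjoints, we may assume that $(X,X')=(A,B)=(A_r,B_s)$. We may also assume that $x,w$ are contractions in $M_{\rm alg}$. Indeed, under Kaplansky approximation the products converge in $L^1$, and $L^2$ bounds pass to such limits.

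Put $a=e_Ax$ and $b=e_Bw$. Then
$$\|a^*b\|_2^2=\sum_g\langle(aa^*)_g,(bb^*)_g\rangle,\qquad(aa^*)_g=\sum_{h\in A\cap gA}x_hx_{g^{-1}h}^*,$$
and similarly for $b$.

By the operator Cauchy–Schwarz inequality, all these coefficients have operator norm at most $1$. So the terms with $g\in E$ contribute at most $|E(r)|$.

Suppose that $g\notin E$ gives a nonzero term. By Lemma 3.1(3), the set $A\cap gA$ equals $A$ or $gA$. Hence $(aa^*)_g$ equals $(ax^*)_g$ or $(xa^*)_g$. Likewise, $(bb^*)_g$ equals $(bw^*)_g$ or $(wb^*)_g$. The four elements $ax^*,xa^*,bw^*,wb^*$ have $2$-norm at most $1$. By Cauchy–Schwarz, these terms contribute at most $2$. ∎

### Ultrapowers

Fix a free ultrafilter $\omega$ on $\mathbb N$, and let $\mathcal U$ be the Hilbert space ultrapower of $L^2(M)$. It contains $L^2(M^\omega)$. The projections $e_X$, and left and right multiplication by $M$, act on $\mathcal U$ coordinatewise.

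Call $\eta\in\mathcal U$ *null* if $e_{\{g\}}\eta=0$ for all $g\in G$. Put
$$\mathcal H=\{\eta\in L^2(M^\omega):\eta\text{ is null}\},\qquad\mathcal H(X)=\{\eta\in\mathcal H:e_X\eta=\eta\}.$$
The space $\mathcal H$ is the orthogonal complement of $N^\omega\vee L(G)$ in $L^2(M^\omega)$. It is therefore an $M$-bimodule in which bounded null sequences are dense. By (F1), a group of unitaries $\mathcal G$ contains a null sequence whenever $\mathcal G''\not\prec N$.

The projections $e_X$ need not preserve $L^2(M^\omega)$. The next lemma is the substitute that we need.

**Lemma 4.2.** *For all $r\ge0$,*
$$\mathcal H\ominus\mathcal H(B_r)\subset\mathcal H(A_{r+c}),\qquad\mathcal H\ominus\mathcal H(A_{r+c})\subset\mathcal H(B_r).$$

*Proof.* Let $p$ be the projection of $\mathcal U$ onto $L^2(M^\omega)$, and put $T_X=pe_Xp$. We first show that $T_{X'}T_X=0$ for every separated pair $(X,X')$.

Let $(x_n)$ and $(w_n)$ be sequences of contractions. Put $a_n=e_Xx_n$, $b_n=e_{X'}w_n$ and $f_n^R=1_{[0,R]}(|a_n|)$. Then $\|1-f_n^R\|_2\le1/R$. The vector $(a_nf_n^R)_n$ lies in $M^\omega$. Testing against $M^\omega$ shows that it converges weakly to $p((a_n)_n)$ as $R\to\infty$.

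Since $\tau(b_n^*a_n)=0$, Lemma 4.1 gives
$$|\langle a_nf_n^R,b_n\rangle|=|\tau(b_n^*a_n(1-f_n^R))|\le C/R .$$
Hence $p((a_n)_n)\perp(b_n)_n$. This proves $T_{X'}T_X=0$.

Each $e_{\{g\}}$ preserves $M^\omega$, and so commutes with $p$. Thus $T_X$ preserves $\mathcal H$. For $\eta\in\mathcal H$ we have
$$\|e_{X'}T_X\eta\|^2=\langle T_{X'}T_X\eta,T_X\eta\rangle=0,$$
so $T_X\eta\in\mathcal H(G\setminus X')$. If $\eta\perp\mathcal H(G\setminus X')$, it follows that $\|e_X\eta\|^2=\langle T_X\eta,\eta\rangle=0$.

Apply this to $(X,X')=(B_{r+c},A_r)$ and to $(X,X')=(A_r,B_{r+c})$. ∎

**Definition.** For $k\ge c$, let $\mathcal A_k$ be the set of $y\in M^\omega$ such that
$$\mathcal H(A_r)y\perp\mathcal H(B_{r+k})\quad\text{and}\quad\mathcal H(A_r)y^*\perp\mathcal H(B_{r+k})\qquad\text{for all }r\ge0.$$
A bounded subset of $M$ is *$k$-quiet* if every sequence in it defines an element of $\mathcal A_k$. It is *quiet* if it is $k$-quiet for some $k$. A subalgebra is quiet if its unit ball is quiet.

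The set $\mathcal A_k$ is a weakly closed, self-adjoint linear subspace of $M^\omega$, and it is an $N^\omega$-bimodule.

By the last assertion of Lemma 3.1(4),
$$e_{B_{r+c}}\big((e_{A_r}\eta)x\big)=0\qquad\text{for all null }\eta\in\mathcal U\text{ and }x\in M_{\rm alg}.\tag{4.1}$$
Hence $M_{\rm alg}\subset\mathcal A_c$, and so $M\subset\mathcal A_c$.

**Lemma 4.3.** *Let $y\in\mathcal A_k$ be a contraction, let $l=k+2c$, and let $\eta,\zeta\in\mathcal H$.*

1. *We have $|\langle\eta y,\zeta\rangle|\le\|e_{B_r}\eta\|\|\zeta\|+\|\eta\|\|e_{A_{r+l}}\zeta\|$.*
2. *Suppose that $\eta y$ is null. If $\eta\in\mathcal H(A_r)$, then $\eta y\in\mathcal H(A_{r+l})$. If $\eta\in\mathcal H(B_{r+l})$, then $\eta y\in\mathcal H(B_r)$.*

*Proof.* (1) Subtract from $\eta$ its projection onto $\mathcal H(B_r)$, and from $\zeta$ its projection onto $\mathcal H(A_{r+l})$. These projections have norms at most $\|e_{B_r}\eta\|$ and $\|e_{A_{r+l}}\zeta\|$. By Lemma 4.2, the remainders satisfy $\eta'\in\mathcal H(A_{r+c})$ and $\zeta'\in\mathcal H(B_{r+c+k})$. So $\langle\eta'y,\zeta'\rangle=0$, and the inequality follows.

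(2) In the first case, $\eta y\perp\mathcal H(B_{r+k})$. In the second case, $\eta y\perp\mathcal H(A_{r+c})$. Now apply Lemma 4.2. ∎

### Permanence of quietness

**Proposition 4.4.**

1. *If $\mathcal G\subset M$ is a quiet group of unitaries and $\mathcal G''\not\prec N$, then $\mathcal G''$ is quiet.*
2. *If $Q\subset M$ is a quiet subalgebra and $Q\not\prec N$, then $\mathcal N(Q)''$ is quiet.*
3. *The subalgebra $L(G)$ is not quiet.*

*Proof.* We prove (1) and (2) together. In case (1), let $\mathcal T$ be the unit ball of $\mathcal G''$. In case (2), let $\mathcal G$ be the unitary group of $Q$ and let $\mathcal T=\mathcal N(Q)$. It suffices to show that $\mathcal T$ is quiet, since in case (2) we can then apply (1) to $\mathcal T$.

Let $\mathcal G$ be $k$-quiet and put $l=k+2c$. Fix a null sequence $x=(x_m)$ in $\mathcal G$. For every $z\in\mathcal T$ there is a null sequence $x^z$ in $\mathcal G$ such that
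$$(x^z)^*zx\in\mathcal A_k.\tag{4.2}$$
In case (1), take $x^z=x$. Then (4.2) holds for $z\in\mathcal G$, and hence for $z\in\mathcal G''$ by linearity and weak closedness. In case (2), take $x^z=zxz^*$. Then $(x^z)^*zx=z\in M\subset\mathcal A_k$.

Let $z_n\in\mathcal T$. Let $\eta=(a_n)\in\mathcal H(A_r)$ and $\zeta=(b_n)\in\mathcal H(B_{r+3l})$, where $a_n,b_n\in M$ have $2$-norm $1$.

For each fixed $n$, the vectors $a_nx^{z_n}$ and $b_nx$ belong to $\mathcal H$. By (4.2) and Lemma 4.3(1),
$$|\langle a_nz_n,b_n\rangle|=\big|\big\langle(a_nx^{z_n})\big((x^{z_n})^*z_nx\big),\,b_nx\big\rangle\big|\le\|e_{B_{r+l}}(a_nx^{z_n})\|+\|e_{A_{r+2l}}(b_nx)\|.$$

Let $F_n$ be finite sets increasing to $G$. We can choose a term $v_n$ of $x^{z_n}$ and a term $w_n$ of $x$ such that
$$|\langle a_nz_n,b_n\rangle|\le\|e_{B_{r+l}}(a_nv_n)\|_2+\|e_{A_{r+2l}}(b_nw_n)\|_2+\tfrac1n\tag{4.3}$$
and $\|e_{F_n}(a_nv_n)\|_2+\|e_{F_n}(b_nw_n)\|_2\le1/n$.

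The unitaries $v=(v_n)$ and $w=(w_n)$ belong to $\mathcal A_k$, and $\eta v$ and $\zeta w$ are null. Lemma 4.3(2) gives $\eta v\in\mathcal H(A_{r+l})$ and $\zeta w\in\mathcal H(B_{r+2l})$. So the right side of (4.3) tends to $0$ along $\omega$. Since $\mathcal T$ is self-adjoint, it is $3l$-quiet.

(3) Given $k$, use Lemma 3.1(1) to choose $g_n\in A_\theta$ and $h_n\in B_{\theta+k}$ tending to infinity. Then $(u_{g_n})\in\mathcal H(A_\theta)$ and $(u_{h_n})\in\mathcal H(B_{\theta+k})$. Hence $(u_{g_n^{-1}h_n})\notin\mathcal A_k$. ∎

### Producing quiet subalgebras

The projections $e_X$ define a representation of $\ell^\infty(G)=C(\beta G)$ on $\mathcal U$. Let $\Pi$ be the spectral projection of the Borel set $\beta G\setminus\Omega$. It commutes with every $e_X$. By Lemma 3.2, it also commutes with left and right multiplication by $M_{\rm alg}$.

**Proposition 4.5.** *Let $Q\subset M$ satisfy $\mathcal N(Q)'\cap M=\mathbb C$. Suppose that $y=(y_m)$ is a null sequence of unitaries in $Q'\cap M$ with $\Pi y\ne0$. Then $Q$ is quiet.*

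*Proof.* Define a contraction $V:L^2(M)\to\mathcal U$ by $Va=\Pi(ay)$. It is left $M_{\rm alg}$-modular, and its range consists of null vectors. Hence $V^*V$ is right multiplication by a positive contraction $d\in M$. We have $\tau(d)=\|\Pi y\|^2>0$.

*Step 1. If $(X,X')$ is separated and $(a_n)\in\mathcal H(X)$, then $\lim_\omega\|e_{X'}Va_n\|=0$.*

For a finite set $F\subset G$, let $\Pi_F$ be the spectral projection of
$$\{\alpha\notin\Omega:\ g^{-1}X'\notin\alpha\text{ for all }g\in X\setminus F\}.$$
By Lemma 3.1(4), $\Pi_F$ increases to $\Pi$ as $F$ increases to $G$. Moreover, $\Pi_F$ commutes with $N$, and $e_{X'}u_g\Pi_F=0$ for $g\in X\setminus F$.

Let $(x_n)$ be a bounded null sequence in $M_{\rm alg}$. For fixed $n$, we have $\|e_{X'}Vx_n\|^2=\langle Vx_n,e_{X'}(x_ny)\rangle$ and
$$Vx_n=V(x_n-e_Xx_n)+(e_Xx_n)\Pi_Fy+(e_Xx_n)(\Pi-\Pi_F)y .$$
Pair each term with $e_{X'}(x_ny)$. In the second term, only the coefficients indexed by $F$ contribute. For the third term, apply Lemma 4.1 to $x_n$ and $x_ny_m$. This gives
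$$\|e_{X'}Vx_n\|^2\le\Big(\|x_n-e_Xx_n\|_2+\sum_{g\in F}\|(x_n)_g\|_2\Big)\|x_n\|_2+C\|x_n\|^2\|(\Pi-\Pi_F)y\| .$$
Let $n\to\omega$, and then let $F$ increase to $G$. We obtain
$$\lim_\omega\|e_{X'}Vx_n\|^2\le\lim_\omega\|x_n-e_Xx_n\|_2\,\|x_n\|_2 .$$
Both sides are continuous for the Hilbert space norm. So the inequality holds on all of $\mathcal H$, which proves Step 1.

*Step 2. For every $q\in Q^\omega$ and $r\ge0$, we have $\mathcal H(A_r)\,qd\perp\mathcal H(B_{r+3c})$.*

First let $q\in Q$ be a contraction and let $a,b\in M$. Choose contractions $q^{(i)}\in M_{\rm alg}$ converging to $q$ in $\|\cdot\|_2$. Since $q$ commutes with $y$,
$$V(aq)=\Pi(ayq)=\lim_i\,(Va)q^{(i)} .$$
Therefore (4.1) yields
$$|\langle aqd,b\rangle|=|\langle V(aq),Vb\rangle|\le\|e_{B_{r+c}}Va\|\,\|b\|_2+\|a\|_2\,\|e_{A_{r+2c}}Vb\| .$$
The bound does not depend on $q$. Step 2 now follows from Step 1, applied to the pairs $(A_r,B_{r+c})$ and $(B_{r+3c},A_{r+2c})$.

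*Step 3. Removing $d$.*

Let $\eta\in M^\omega$ and let $u\in M$ be a unitary. Approximating $u$ by contractions in $M_{\rm alg}$ gives $\|\Pi(\eta u)\|\le\|\Pi\eta\|$. By symmetry, equality holds.

Now let $u\in\mathcal N(Q)$. The sequence $uyu^*$ is again a null sequence of unitaries in $Q'\cap M$. Since $\|\Pi(auyu^*)\|=\|V(au)\|$, its associated element is $udu^*$. So Step 2 also holds with $udu^*$ in place of $d$.

The weakly closed convex hull of the elements $udu^*$ contains $\mathbb E_{\mathcal N(Q)'\cap M}(d)=\tau(d)1$. Thus Step 2 holds with $1$ in place of $d$, and $Q$ is $3c$-quiet. ∎

### The dichotomy

**Theorem 4.6.** *Let $\Gamma=\Gamma_1\times\dots\times\Gamma_m$ be a product of countable acylindrically hyperbolic groups. Let $M=N_0\otimes L(\Gamma)$ with $N_0$ tracial, and put $N_j=N_0\otimes L(\prod_{i\ne j}\Gamma_i)$. Let $Q\subset M$ be non-amenable, with $\mathcal N(Q)'\cap M=\mathbb C$ and $Q\lessdot L(\Gamma)$.*

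*Then, for some $j\in\{1,\dots,m\}$, either $Q'\cap M\prec N_j$, or $Q$ is quiet for the decomposition $M=N_j\otimes L(\Gamma_j)$.*

*Proof.* Suppose not. Let $E_j,\Omega_j,\mu_n^j,\Pi_j$ be the objects constructed above for the $j$-th decomposition.

By (F1), there is a sequence $y$ of unitaries in $Q'\cap M$ that is null for every $j$. By Proposition 4.5, $\Pi_jy=0$ for all $j$. Thus $y$ belongs to
$$\mathcal K=\prod_j(1-\Pi_j)\,\mathcal U .$$
This space is invariant under the left action $\lambda$ and the right action $\rho$ of $N_0\odot\mathbb C\Gamma$.

Let $\mathcal D\subset B(\mathcal K)$ be the abelian von Neumann algebra generated by the right invariant bounded Borel functions on the sets $\Omega_j$. It is normalized by $\lambda(\Gamma)$. Put $\mathcal B=\mathcal D\vee\lambda(\Gamma)''$. This algebra commutes with $\rho(N_0\odot\mathbb C\Gamma)$.

*We claim that $\mathcal B$ is injective.* This is the usual argument for amenable actions. Put $E=\prod_jE_j$. For $\gamma\in\Gamma$, define
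$$\nu_n(\gamma E)=\prod_j\mu_n^j(\,\cdot\,)(\gamma_jE_j)\in\mathcal D_+ .$$
Then $\sum_{Y\in\Gamma/E}\nu_n(Y)=1$. By Lemma 3.2 and dominated convergence, for every $\gamma\in\Gamma$,
$$\sum_{Y\in\Gamma/E}|\lambda_\gamma\nu_n(Y)\lambda_\gamma^*-\nu_n(\gamma Y)|\to0\quad\text{strongly}.$$
Since $E$ is amenable, there is a conditional expectation $\Phi:\mathcal D'\to\mathcal D'\cap\lambda(E)'$. Consider the unital completely positive maps
$$T\mapsto\sum_{\gamma E\in\Gamma/E}\nu_n(\gamma E)\,\lambda_\gamma\Phi(T)\lambda_\gamma^*\qquad(T\in\mathcal D').$$
Any point-ultraweak cluster point of these maps is a conditional expectation onto $\mathcal D'\cap\lambda(\Gamma)'=\mathcal B'$. The algebra $\mathcal D'$ is of type I. Hence $\mathcal B'$ is injective, and so is $\mathcal B$. This proves the claim.

Injective algebras are semidiscrete. So the multiplication map $\mathcal B\odot\mathcal B'\to B(\mathcal K)$ is continuous for the minimal tensor norm; see [BO].

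Let $\mathcal K_0$ be the closed span of $MyM$. It is a normal $M$-bimodule contained in $\mathcal K\cap L^2(M^\omega)$. Restriction to $\mathcal K_0$ gives normal surjections
$$\lambda(\Gamma)''\to L(\Gamma),\qquad\rho(N_0\odot\mathbb C\Gamma)''\to M^{\rm op}.$$
A normal surjective $*$-homomorphism has a $*$-homomorphic section. Here the two sections take values in $\mathcal B$ and $\mathcal B'$. Hence the representation of $L(\Gamma)\odot M^{\rm op}$ on $\mathcal K_0$ is continuous for the minimal norm.

The map $a\mapsto ay$ embeds ${}_{L(\Gamma)}L^2(M)_Q$ into $\mathcal K_0$. So this bimodule is weakly contained in the coarse bimodule $\ell^2(\Gamma)\otimes L^2(Q)$.

Since $Q\lessdot L(\Gamma)$, and Connes fusion preserves weak containment, we obtain weak containments of $M$-$Q$-bimodules
$$L^2(M)\ \subset_{\rm weak}\ L^2(M)\otimes_{L(\Gamma)}L^2(M)\ \subset_{\rm weak}\ L^2(M)\otimes L^2(Q).$$
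Thus $Q$ is amenable, a contradiction. ∎

## 5. A splitting criterion

The results of this section hold for arbitrary icc groups.

**Lemma 5.1.** *Let $\mathcal M=A\otimes B$ with $A,B$ II$_1$ factors. Let $A_0,B_0$ be commuting II$_1$ subfactors with $(A_0\vee B_0)'\cap\mathcal M=\mathbb C$. If $A_0\prec A$ and $B_0\prec B$, then $uA_0u^*\subset A^s$ and $uB_0u^*\subset B^{1/s}$ for some unitary $u$ and some $s>0$.*

*Proof.* The center of $A_0'\cap\mathcal M$ commutes with $A_0\vee B_0$, so it is trivial. By (F4) we may assume that $A_0\subset A$. Then $C=A_0'\cap A$ is a factor and $B_0\subset C\otimes B$.

For $a,a'\in A$ and $x\in C\otimes B$, we have $\mathbb E_B(axa')=\mathbb E_B(\mathbb E_C(a'a)x)$. So (F1) gives $B_0\prec_{C\otimes B}B$. Passing to relative commutants in $C\otimes B$ gives $C\prec\mathbb C$.

Thus $C$ is a matrix algebra. The decomposition $\mathcal M=(C'\cap A)\otimes(C\otimes B)$ is the required re-amplification. ∎

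For $\mathcal M=A\otimes B$, define the *partial flip* $\sigma_A\in\mathrm{Aut}(\mathcal M\otimes\mathcal M)$ by
$$\sigma_A(ab\otimes a'b')=a'b\otimes ab'\qquad(a,a'\in A,\ b,b'\in B).$$
Re-amplification and unitary conjugation change $\sigma_A$ only by an inner automorphism (compare [IM]).

To see this, let $\mathcal M=\tilde A\otimes\tilde B$ be the new decomposition. There is a nonzero partial isometry $v$ that conjugates a corner $pAp\otimes qBq$ onto a corner $\tilde p\tilde A\tilde p\otimes\tilde q\tilde B\tilde q$, factor by factor. Then $\mathrm{Ad}(v\otimes v)$ intertwines $\sigma_A$ and $\sigma_{\tilde A}$ on the corresponding corners. Since $\mathcal M\otimes\mathcal M$ is a factor, the two automorphisms differ by an inner one.

**Theorem 5.2.** *Let $M=L(H)=P\otimes Q$ with $P,Q$ II$_1$ factors. Suppose that $\Delta(P)\prec M\otimes P$ and $\Delta(Q)\prec M\otimes Q$. Then $H=H_1\times H_2$, where $uL(H_1)u^*=P^s$ and $uL(H_2)u^*=Q^{1/s}$ for some unitary $u$ and some $s>0$.*

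*Proof.* *Step 1. The partial flip respects the comultiplication.*

By flip symmetry, (F2) and (F3), we have $\Delta(P)\prec P\otimes P$ and $\Delta(Q)\prec Q\otimes Q$. Lemma 5.1 gives a decomposition $M\otimes M=A\otimes B$ with $\Delta(P)\subset A$ and $\Delta(Q)\subset B$. It is unitarily conjugate to a re-amplification of $(P\otimes P)\otimes(Q\otimes Q)$. Thus
$$(\Delta\otimes\Delta)\circ\sigma_P=\sigma_A\circ(\Delta\otimes\Delta),$$
and $\sigma_A$ equals $\sigma_{P\otimes P}$ up to an inner automorphism.

Put $\Lambda=H\times H$, and let $\Delta_\Lambda$ be its comultiplication. Exchange the two middle legs of $M^{\otimes4}$. This turns $\Delta\otimes\Delta$ into $\Delta_\Lambda$, and $\sigma_{P\otimes P}$ into $\sigma_P\otimes\sigma_P$. So there is a unitary $W$ with
$$\Delta_\Lambda\circ\sigma_P=\mathrm{Ad}\,W\circ(\sigma_P\otimes\sigma_P)\circ\Delta_\Lambda .$$

*Step 2. The partial flip comes from a group automorphism.*

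For $\gamma\in\Lambda$, the unitary $x=\sigma_P(v_\gamma)$ satisfies $\Delta_\Lambda(x)=W(x\otimes x)W^*$. With $Z=(W\otimes1)(1\otimes W^*)$, we get
$$\langle Z(x\otimes\Delta_\Lambda(x))Z^*,\ \Delta_\Lambda(x)\otimes x\rangle=1.\tag{5.1}$$

For $a,b\in\Lambda^3$, expand $\langle v_a(x\otimes\Delta_\Lambda(x))v_b,\Delta_\Lambda(x)\otimes x\rangle$ in Fourier coefficients. The result is the sum of $x_sx_t\overline{x_{s'}x_{t'}}$ over the solutions of
$$(a_1sb_1,\ a_2tb_2,\ a_3tb_3)=(s',s',t').$$
Each of $s,t,s',t'$ determines the other three. By Cauchy–Schwarz, the sum has modulus at most $\mathrm{ht}(x)^2$.

Now approximate $Z$ in $\|\cdot\|_2$ by contractions in $\mathbb C\Lambda^3$. Then (5.1) shows that $\inf_\gamma\mathrm{ht}(\sigma_P(v_\gamma))>0$. By (F6), there are a unitary $w$ and $\delta\in\mathrm{Aut}(\Lambda)$ with $w\sigma_P(v_\gamma)w^*\in\mathbb Tv_{\delta(\gamma)}$ for all $\gamma$.

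*Step 3. Splitting $H$.*

Put $\Lambda_1=\delta(1\times H)$ and $\Lambda_2=\delta(H\times1)$. Then $\Lambda=\Lambda_1\times\Lambda_2$. Inside $M\otimes M$ we have
$$L(\Lambda_1)=w(P\otimes Q)w^*,\qquad L(\Lambda_2)=w(Q\otimes P)w^* .$$

Since $H$ has trivial center, $H\times1$ is the centralizer of $1\times H$. Every centralizer in $\Lambda_1\times\Lambda_2$ is the product of its intersections with the two factors. So $H=H_1\times H_2$, where $H_l\times1=(H\times1)\cap\Lambda_l$.

Now $L(H_1)\otimes1\subset w(P\otimes M)w^*$, so $L(H_1)\prec_MP$ by (F1). Likewise, $L(H_2)\prec_MQ$. Since $M$ intertwines into neither $P$ nor $Q$, both $H_l$ are nontrivial. Hence both $L(H_l)$ are II$_1$ factors.

Lemma 5.1 gives $uL(H_1)u^*\subset P^s$ and $uL(H_2)u^*\subset Q^{1/s}$. Taking relative commutants shows that these inclusions are equalities. ∎

## 6. Proofs of the main results

We will absorb amplifications into an auxiliary hyperfinite tensor factor.

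**Proposition 6.1.** *Let $M=L(H)=M_0\otimes M_1\otimes\dots\otimes M_n$, where $M_0$ is the hyperfinite II$_1$ factor and $M_i=L(G_i)$ with $G_i\in\mathscr G$ for $1\le i\le n$. Put $M_{\hat i}=M_i'\cap M$ and $N_i=M\otimes M_{\hat i}$. Then $\Delta(M_{\hat i})\prec N_i$ for all $1\le i\le n$.*

*Proof.* Assign to each $G_j$ one of the types (a), (b), (c) that it has.

The algebra $\Delta(M)$ is generated by unitaries that normalize both $\Delta(M_i)$ and $\Delta(M_{\hat i})$. So, by (F2), for these two subalgebras $\prec$ implies $\prec^s$, and hence $\lessdot$.

*Step 1. For every $i$ there is an index $j=\kappa(i)$ such that*
$$\Delta(M_i)\not\lessdot N_j\qquad\text{and}\qquad\Delta(M_{\hat i})\lessdot N_j .$$
*Moreover, $\Delta(M_{\hat i})\prec N_j$ if $G_j$ has type (a) or (c).*

Put $Q=\Delta(M_i)$, $P=\Delta(M_{\hat i})$ and $J=\{j\ge1:Q\not\lessdot N_j\}$. Note that $M\otimes M=N_j\otimes L(G_j)$.

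If some $j\in J$ has type (c), then $P\prec N_j$ by relative solidity.

Suppose that some $j\in J$ has type (b), say $G_j=K_1*_\Sigma K_2$. We apply (F7)(1). Since $N_j\otimes L(\Sigma)\lessdot N_j$ and $j\in J$, neither $Q\prec N_j\otimes L(\Sigma)$ nor $P\vee Q\lessdot N_j\otimes L(\Sigma)$ can hold. Since $K_l$ has infinite index in $G_j$, (F5) excludes $P\vee Q=\Delta(M)\prec N_j\otimes L(K_l)$. Therefore $P\prec N_j\otimes L(\Sigma)$, and so $P\lessdot N_j$.

It remains to treat the case where every $j\in J$ has type (a). Put $G_J=\prod_{j\in J}G_j$. By flip symmetry and (F3),
$$Q\lessdot(M_0\otimes L(G_J))\otimes(M_0\otimes L(G_J))\lessdot L(G_J\times G_J).$$
Since $Q$ is non-amenable, $J$ is nonempty.

Apply Theorem 4.6 to $Q\subset M\otimes M$, with $\Gamma=G_J\times G_J$. By flip symmetry, we may take the resulting coordinate in the second leg. So there is $j\in J$ such that either $P\prec N_j$, or $Q$ is quiet for the decomposition $N_j\otimes L(G_j)$.

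We exclude the second alternative. Since $j\in J$, we have $Q\not\prec N_j$. If $Q$ were quiet, then $\Delta(M)\subset\mathcal N(Q)''$ would be quiet, by Proposition 4.4(2). In particular, the group $\{v_h\otimes v_h\}_{h\in H}$ would be quiet.

Now $v_h\otimes1\in N_j$, and each $\mathcal A_k$ is an $N_j^\omega$-bimodule. So the group $\{1\otimes v_h\}_{h\in H}$ would be quiet too. It generates $1\otimes M$, and $1\otimes M\not\prec N_j$. By Proposition 4.4(1), the algebra $1\otimes M$ would be quiet. But it contains $1\otimes L(G_j)$, which contradicts Proposition 4.4(3).

*Step 2. We have $\kappa(i)=i$ for all $i$.*

We first observe that, for subalgebras $A,B,C\subset M$,
$$\Delta(A)\lessdot M\otimes B\ \text{ and }\ \Delta(B)\lessdot M\otimes C\quad\Longrightarrow\quad\Delta(A)\lessdot M\otimes C.\tag{6.1}$$
Indeed, relative amenability is preserved under enlarging the ambient algebra and under tensoring all the algebras with $M$. Hence, in $M^{\otimes3}$,
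$$(\Delta\otimes\mathrm{id})\Delta(A)=(\mathrm{id}\otimes\Delta)\Delta(A)\ \lessdot\ M\otimes\Delta(B)\ \lessdot\ M\otimes M\otimes C .$$
Let $\langle M,C\rangle$ denote the basic construction. We obtain a $(\Delta\otimes\mathrm{id})\Delta(A)$-central state on $M\otimes M\otimes\langle M,C\rangle$ that extends the trace. Composing it with $\Delta\otimes\mathrm{id}$ gives a $\Delta(A)$-central state on $M\otimes\langle M,C\rangle$ that extends the trace. This proves (6.1).

Put $j=\kappa(i)$. By Step 1 and (6.1), we have $\Delta(M_{\hat i})\lessdot N_{\kappa(j)}$. If $j\ne i$, then $M_j\subset M_{\hat i}$, and so $\Delta(M_j)\lessdot N_{\kappa(j)}$. This contradicts Step 1.

Steps 1 and 2 prove the proposition for indices of type (a) or (c).

*Step 3. Indices of type (b).*

Write the first vertex group of $G_i$ as $K^1\times K^2$, as in the definition of $\mathcal C_{AFP}$. Put $P_l=\Delta(L(K^l))$ for $l=1,2$. For every $j\ne i$ we have $P_l\subset\Delta(M_{\hat j})$, so $P_l\lessdot N_j$.

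Suppose that $P_lp\lessdot N_i$ for a nonzero projection $p$ in the relative commutant of $P_l$. Then (F3) gives $P_lp\lessdot M\otimes M_0\lessdot M\otimes1$, contradicting (F5).

So (F7)(2) applies with $P_0=\Delta(M_{\hat i})$. It gives $\Delta(M_{\hat i})\prec N_i$. ∎

### Stabilization

Let $G=G_1\times\dots\times G_n$. Write $S=L(G)^t=S_1\otimes\dots\otimes S_n$, with $S_1=L(G_1)^t$ and $S_i=L(G_i)$ for $i\ge2$. Put $S_{\hat i}=S_i'\cap S$.

Let $R=L(\mathfrak S_\infty)$ be the hyperfinite II$_1$ factor, where $\mathfrak S_\infty$ is the finitary symmetric group. Re-amplifying $S_1\otimes R$ as $L(G_1)\otimes R^t$ gives
$$M:=S\otimes R=M_0\otimes L(G_1)\otimes\dots\otimes L(G_n),\qquad M_0=R^t .$$
The algebra $M_{\hat i}=L(G_i)'\cap M$ contains $S_{\hat i}$. It equals $S_{\hat i}\otimes R$ for $i\ge2$, and it is a re-amplification of $S_{\hat1}\otimes R$ for $i=1$.

### Proof of Theorem A

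We argue by induction on $n$. The case $n=1$ is trivial.

Let $n\ge2$ and $S=L(H)$. Then $H$ is countable and icc, and $M=L(H\times\mathfrak S_\infty)$. The comultiplication of $M$ restricts to that of $S$. Proposition 6.1, together with (F4) and (F1), gives
$$\Delta(S_{\hat i})\prec_{S\otimes S}S\otimes S_{\hat i}\qquad(1\le i\le n).$$

In particular, $\Delta(S_n)\prec^sS\otimes S_{\hat i}$ for every $i<n$, by (F2). By (F3), it follows that $\Delta(S_n)\prec S\otimes S_n$.

We can now apply Theorem 5.2 to $S=S_{\hat n}\otimes S_n$. It gives $H=H'\times H_n$ with, up to unitary conjugacy,
$$L(H')=L(G_1\times\dots\times G_{n-1})^{ts},\qquad L(H_n)=L(G_n)^{1/s}.$$
Apply the induction hypothesis to $H'$. ∎

### Proof of Corollary B

(1) Given an isomorphism $L(G)^t\to L(H)$, Theorem A yields isomorphisms $L(G_i)^{t_i}\to L(H_i)$ with $\prod_it_i=t$.

If the $G_i$ are W\*-superrigid, then every $t_i=1$. If they are W\*-superrigid for $t\le1$, then every $t_i\ge1$. In that case $t\le1$ again forces every $t_i=1$.

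So, up to unitary conjugacy, the given isomorphism is a tensor product of isomorphisms of the form (1.1). It therefore has the form (1.1).

(2) The group $G$ has trivial amenable radical, so $C_r^*(G)$ has a unique trace [BKKO]. Hence every isomorphism $C_r^*(G)\to C_r^*(H)$ preserves the canonical traces and extends to an isomorphism $L(G)\to L(H)$. Now apply (1).

Finally, an acylindrically hyperbolic group has finite amenable radical [Os, §7]. This radical is trivial if the group is icc. ∎

The hypotheses of Corollary B hold for $\mathcal C^0_{AFP}$ by [CD, Theorem A with $n=1$, and Lemma 2.12]. They hold for $\mathcal{AT}$, in the version with $t\le1$, by [ACF, Theorem 1.3].

### Proof of Theorem C

Let $S=P\otimes Q$. One of the two factors is non-amenable, say $Q$. Inside $M=M_0\otimes L(G)$, the subalgebra $Q$ is regular, and $Q\lessdot L(G)$ because $M_0$ is amenable.

By Theorem 4.6, there is $j$ such that either $P\prec_MM_{\hat j}$, or $Q$ is quiet for $M=M_{\hat j}\otimes L(G_j)$. In the latter case $Q\prec_MM_{\hat j}$, by Proposition 4.4(2) and (3). So, after possibly interchanging $P$ and $Q$, (F4) and (F1) give $P\prec_SS_{\hat j}$.

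If $n=1$, then $S_{\hat j}=\mathbb C$, which is impossible because $P$ is diffuse. This proves primeness.

Let $n\ge2$. By (F4), after a unitary conjugation and a re-amplification we have $P\subset S_{\hat j}$. Put $Q_0=P'\cap S_{\hat j}$. The splitting theorem for intermediate subalgebras [GK] gives
$$S_{\hat j}=P\otimes Q_0,\qquad Q=Q_0\otimes S_j .$$
If $Q_0$ is a matrix algebra, we absorb it into the amplification and are done. Otherwise $Q_0$ is a II$_1$ factor, and we apply induction on $n$ to $S_{\hat j}=P\otimes Q_0$. ∎
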